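\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Ycal}{\mathcal{Y}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\gfr}{\mathfrak{g}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\del}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\sig}{\sigma}
\newcommand{\Sig}{\Sigma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\tet}{\theta}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}

\swapnumbers \theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
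\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\begin{document}

\title{Prime stationary systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Stationary systems, prime systems, proximal factors, stationary random subgroups, rank one, hyperbolic groups}
\subjclass[2020]{Primary 22D40, 37A40. Secondary 22E40, 20F67, 60B15}

\begin{abstract}
Furstenberg and Glasner asked whether there is a nontrivial ergodic stationary system which has neither a nontrivial proximal factor nor a nontrivial measure preserving factor. We show that there is, and that it can even be prime. Such systems exist for every simple Lie group of real rank one with any admissible measure, and for every non-elementary hyperbolic group with any admissible measure of finite first moment. It follows that a semisimple Lie group admits such a system exactly when it has a factor of rank one. We also show that every noncompact semisimple Lie group has an ergodic stationary system which is not a tower of proximal and measure preserving extensions.
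\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

A structure theorem in ergodic theory builds an arbitrary system out of extensions of a few simple kinds. For the stationary actions of a group $G$ with a probability measure $m$, two kinds suggest themselves: the measure preserving extensions and the proximal ones. Furstenberg and Glasner \cite{FG} proved that every stationary system, after it is replaced by a proximal extension, becomes a measure preserving extension of a proximal system. They wanted to know whether this replacement is really needed, or whether a system can be analyzed through its own factors. As a test they asked whether some ergodic system, for some $G$ and $m$, has no nontrivial factor of either kind \cite[Problem 4.8]{FG}.

The work of Nevo and Zimmer gave reason to hope for an analysis through factors. If $G$ is semisimple and has no factor of real rank one, then every ergodic system is either measure preserving or has a nontrivial flag manifold as a factor (\cite{NZ3}; see \cite{BZ} for a refinement). In rank one there are systems of positive entropy without proximal factors (\cite{NZ1}, \cite{NZ2}), and further systems of this type are described in \cite{FG}. Each example of this type in \cite{FG}, however, has a nontrivial measure preserving factor. A structure theorem of a different nature, in terms of weakly mixing extensions, is due to Edeko \cite{E}.

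We answer the question of Furstenberg and Glasner, and show that the phenomenon they asked about occurs throughout rank one, in its most extreme form. Call a nontrivial system prime if its only factors are itself and a point. For every simple Lie group of real rank one and every admissible $m$ there is a continuum of prime ergodic systems which are neither proximal nor measure preserving (theorem \ref{lie}). There is such a system also for every non-elementary hyperbolic group and every admissible $m$ of finite first moment (theorem \ref{hyp}), for instance for the simple random walk on a free group. For semisimple groups this settles the matter in two ways. A first factor, proximal or measure preserving, always exists if and only if the group has no factor of rank one (theorem \ref{char}). And in no rank can one always go on and reach the whole system by a tower of such extensions, even a transfinite one (theorem \ref{tower}).

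The method is to control all the factors of a system through its stabilizers, which can only grow when one passes to a factor. We construct discrete subgroups so large that no invariant random proper subgroup contains them, and so evenly spread that all limits of their conjugates have the same property. A stationary measure on these limits has no nontrivial measure preserving factor. Enlarging the stabilizers as far as possible then gives a prime factor. Stationary measures on limits of conjugates were used by Fraczyk and Gelander \cite{FrG}, and were studied in negative curvature by Gekhtman and Levit \cite{GL}. A reader who wants just one example will find in section \ref{sec-ex} a smooth action of $PSL(2,\R)$ on a closed $4$-manifold.

\section{Stationary systems and their stabilizers}

{\bf Definitions:} Throughout, $G$ is a locally compact second countable group and $m$ is an {\bf admissible} probability measure on it. This means that the support of $m$ generates $G$ as a semigroup and that some convolution power of $m$ is absolutely continuous. An {\bf $m$-system} $\Xcal=(X,\mu)$ is a standard Borel $G$-space with a probability measure satisfying $m*\mu=\mu$. Such a measure is quasi-invariant. The system is {\bf ergodic} if invariant sets are null or conull, or equivalently if $\mu$ is extreme among the stationary measures. It is {\bf trivial} if $\mu$ is a point mass. A {\bf homomorphism} $\pi:(X,\mu)\to(Y,\nu)$ onto a {\bf factor} is an equivariant measurable map with $\pi_*\mu=\nu$. A nontrivial system is {\bf prime} if each of its homomorphisms onto a nontrivial system is an isomorphism.

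Let $\om=(\xi_1,\xi_2,\dots)$ be a sequence of independent elements of $G$ with law $m$. In a compact model of $\Xcal$ the {\bf conditional measures} $\mu_\om=\lim\xi_1\cdots\xi_n\mu$ exist a.s. Their average is $\mu$, and a homomorphism satisfies $\pi_*\mu_\om=\nu_\om$ a.s. As in \cite{FG}, the extension $\pi$ is {\bf proximal} if a.s.\ it is one-to-one on a set of full $\mu_\om$ measure. It is {\bf measure preserving} if the disintegration $y\mapsto\mu_y$ of $\mu$ over $\nu$ is equivariant. With $Y$ a point these give the proximal systems (the $\mu_\om$ are point masses) and the measure preserving systems ($\mu$ is invariant).

For these facts see \cite[section 2]{BS}. An almost everywhere equivariant map agrees a.e.\ with a strictly equivariant Borel map defined on an invariant conull set \cite[Proposition B.5]{Z}, and we always use such versions. Note also that a system for a quotient group of $G$ and the image of $m$ is an $m$-system, with the same factors and the same proximal and measure preserving extensions.

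We will use the following theorem of Furstenberg (\cite{F1}, \cite{F2}; see also \cite{NZ1}).

\begin{thm}\label{furst}
Let $G$ be a connected semisimple Lie group with finite center and let $P$ be a minimal parabolic subgroup. For every parabolic $Q\supset P$ there is a unique stationary measure on $G/Q$, and these are all the proximal systems. Let $\eta$ be the stationary measure on $G/P$. Every $m$-system $(X,\mu)$ carries a unique $P$-invariant probability measure $\la$ with $\mu=\int g\la\,d\eta(gP)$, and a.s.\ $\mu_\om$ is a translate of $\la$.
\end{thm}

The closed subgroups of $G$ form a compact metrizable space in the Chabauty topology, on which $G$ acts by conjugation. An increasing sequence converges there to the closure of its union. We write $\Scal=\Scal(G)$ for the subspace of {\it proper} closed subgroups. In any $m$-system the stabilizers $G_x$ are closed, and $x\mapsto G_x$ is an equivariant Borel map. Two simple remarks will be used repeatedly. First, $G_x\subset G_{\pi(x)}$ for every homomorphism $\pi$. Second, in a nontrivial ergodic system $G_x\ne G$ a.e., since every set of fixed points is invariant.

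By a {\bf simple group} we mean a connected noncompact simple Lie group with trivial center. A subset $A$ of such a group is {\bf irreducible} if $0$ and $\gfr$ are the only subspaces of the Lie algebra $\gfr$ which are invariant under $\Ad(A)$. The next lemma is well known (compare \cite[section 2]{7s}).

\begin{lem}\label{zass}
Let $G$ be a simple group.
\begin{enumerate}
\item A proper closed subgroup containing an irreducible set is discrete.
\item There is an open neighborhood $O$ of $0$ in $\gfr$ such that the exponentials of any basis contained in $O$ generate a dense subgroup.
\item For every irreducible set $A$ there is a neighborhood of $e$ which meets each proper closed subgroup containing $A$ only in $e$.
\end{enumerate}
\end{lem}

\begin{proof}
(1)\ The Lie algebra of the subgroup is an invariant subspace.

(2)\ If $O$ is small then, for $X\in O$, $\ad X$ is given by the logarithmic series in $\Ad(\exp X)$. A subspace invariant under the exponentials of the basis is therefore an ideal, and these exponentials form an irreducible set. If they do not generate a dense group, they generate a discrete one. By the theorem of Zassenhaus \cite[Theorem 8.16]{R}, a discrete group generated by sufficiently small elements lies in a connected nilpotent Lie subgroup. The Lie algebra of the latter contradicts irreducibility.

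(3)\ Suppose that $\exp Y_j\in L_j$, where $A\subset L_j\in\Scal$ and $0\neq Y_j\to0$. We may assume that $Y_j/\|Y_j\|\to Y$. Choose $w_1,\dots,w_d$ in the group generated by $A$ so that the $\Ad(w_i)Y$ form a basis. For large $j$ the $\Ad(w_i)Y_j$ form a basis contained in $O$, whence $L_j=G$, a contradiction.
\end{proof}

By (2), a simple group is an isolated point among its closed subgroups, so that $\Scal(G)$ is compact. The same clearly holds for a finitely generated discrete group.

\section{Prime factors}

\begin{thm}\label{prime}
Suppose that $\Scal(G)$ is compact, and let $\Xcal=(X,\mu)$ be a nontrivial ergodic $m$-system. If no proper closed normal subgroup contains almost all the stabilizers $G_x$, then $\Xcal$ has a prime factor.
\end{thm}

\begin{proof}
Consider the equivariant Borel maps $L:X\to\Scal$ with $L(x)\supset G_x$, ordered by inclusion a.e. The stabilizer map is one of them. With $\{U_i\}$ a countable base for the topology of $G$, the bounded functional
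$$
J(L)=\sum_i2^{-i}\mu\{x:L(x)\cap U_i\neq\emptyset\}
$$
is strictly increasing. Choose $L_1\le L_2\le\cdots$ so that $J(L_{n+1})\ge J(L')-1/n$ for all $L'\ge L_n$, and let $L(x)$ be the closure of $\bigcup_nL_n(x)$. As $\Scal$ is compact, $L(x)\in\Scal$. Thus $L$ is one of our maps, and it is maximal.

The factor $\Ycal=(\Scal,L_*\mu)$ is nontrivial, since otherwise $L(x)$ would be a fixed normal subgroup. Let $\pi$ be a homomorphism of $\Ycal$ onto a nontrivial system, and put $L'(x)=G_{\pi(L(x))}$. This is a.e.\ a proper subgroup. It contains $L(x)$, because a subgroup fixes itself under conjugation. By maximality $L'=L$, so that $z\mapsto G_z$ is an inverse of $\pi$.
\end{proof}

\begin{rmk}
Thus every nontrivial ergodic system of a simple group which is not essentially free has a prime factor. The difficulty is to prevent this factor from being proximal or measure preserving. Prime systems of these two kinds are familiar: $G/Q$ with $Q$ a maximal parabolic, and $G/\Gamma$ with $\Gamma$ a maximal lattice. For prime boundaries of countable groups see \cite{BHO}.
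\end{rmk}

\section{An example}\label{sec-ex}

Let $G=PSL(2,\R)$. We use the foliation of Hirsch \cite{H}. Its harmonic measures were studied in \cite{DV} and its leafwise hyperbolic metrics in \cite{AL}. What matters here is to choose a metric in which lengths vary from leaf to leaf.

For $t\in\T=\R/\Z$ put $\ell(t)=2+\cos2\pi t$. For $s\in\T$ take the oriented hyperbolic pair of pants with a waist labelled $2s$ and two legs labelled $s$ and $s+\frac12$, where a boundary geodesic labelled $t$ has length $\ell(t)$. Identify the pants for $s$ and for $s+\frac12$ by the unique orientation preserving isometry which respects the waist and the labels. These pants form a bundle over a circle. Its boundary consists of a torus of waists and a torus of legs, and on each torus every label occurs once. Glue the waist labelled $t$ to the leg labelled $t$ by an orientation reversing isometry depending smoothly on $t$.

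The result is a closed $3$-manifold, smoothly foliated by oriented hyperbolic surfaces. Let $X$ be the bundle of unit vectors tangent to the leaves. It is a closed $4$-manifold on which $G$ acts smoothly. The orbits are the unit tangent bundles of the leaves, and the stabilizers are the Fuchsian groups which uniformize the leaves. These groups are non-elementary, hence irreducible.

\begin{thm}\label{hirsch}
For every admissible $m$ and every ergodic stationary measure $\mu$ on $X$, the system $(X,\mu)$ is nontrivial and none of its nontrivial factors is proximal or measure preserving.
\end{thm}

\begin{proof}
There is no invariant probability measure on $X$. Indeed, such a measure is locally the product of Haar measure and a holonomy invariant transverse measure. The latter gives a finite nonzero measure $\zeta$ on the circle of labels, which is a transversal meeting every orbit. Crossing a pair of pants from a leg to the waist induces the holonomy $s\mapsto2s$. Hence both $[0,\frac12)$ and $[\frac12,1)$ have measure $\zeta(\T)$, which is absurd.

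Let $\pi:(X,\mu)\to(Y,\nu)$ be a nontrivial factor. Its stabilizers are discrete by lemma \ref{zass}, so it is not proximal (theorem \ref{furst}). We claim that the fibers of $\pi$ are countable. For this it suffices to see that, given a discrete group $\Gamma$, only countably many $x$ have $G_x\subset\Gamma$. If the label $t$ occurs in the leaf of such an $x$, then $\ell(t)$ is the translation length of an element of $\Gamma$. This leaves countably many orbits. In one orbit $Gx_0$, fix noncommuting $a,b\in G_{x_0}$. If $G_{gx_0}\subset\Gamma$, then $g$ is determined by the two elements $gag^{-1},gbg^{-1}$ of $\Gamma$. This proves the claim.

Suppose that $\nu$ is invariant. Integrating the counting measures of the fibers against $\nu$ we get an invariant $\sig$-finite measure $\rho$ on $X$, and $\mu=f\rho$ for some $f$. Stationarity says that $f=\int f\circ g^{-1}dm(g)$. For $c>0$ concavity gives
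$$
\min(f,c)\ge\int\min(f,c)\circ g^{-1}\,dm(g),
$$
and equality holds since the two sides have the same $\rho$-integral. So $\min(f,c)\rho$ is a stationary measure dominated by $\mu$, and by ergodicity it is proportional to $\mu$. As $c$ is arbitrary, $f$ is constant on $\{f>0\}$. This set is invariant modulo $\rho$, by quasi-invariance. Hence $\mu$ is invariant, a contradiction.
\end{proof}

With theorem \ref{prime} this already gives a prime system which is neither proximal nor measure preserving. The example depends on deforming hyperbolic surfaces. For the other groups we need a different mechanism.

\section{Branching subgroups}

In this section and the next, $G$ is either a simple group of real rank one (the {\bf Lie case}) or a non-elementary hyperbolic group (the {\bf discrete case}). In both cases $G$ is unimodular and $\Scal$ is compact.

\medskip

{\bf Definitions:} A {\bf type} is one of the four pairs $\tau=(i,\ep)$ with $i\in\{1,2\}$ and $\ep\in\{0,1\}$. An {\bf alphabet} consists of two elements $c_1,c_2\in G$ and four finite sets $A_\tau\subset G$ such that:
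\begin{enumerate}
\item[(a)] for $\tau\ne\tau'$ the set $A_\tau\cup A_{\tau'}$ generates a dense subgroup of $G$;
\item[(b)] in the Lie case each $A_\tau$ is irreducible and has trivial centralizer.
\end{enumerate}
A closed subgroup $L$ is {\bf branching} if for every word $w=c_{i_1}\cdots c_{i_n}$, $n\ge1$, there is an $\ep$ such that $wA_{(i_n,\ep)}w^{-1}\subset L$. The set $\Bcal$ of branching subgroups is closed, and a closed subgroup which contains a branching subgroup is itself branching.

The index $i$ will rule out measure preserving factors, by the following mass transport argument (for this technique see \cite{BT}). The index $\ep$ will rule out proximal factors in the discrete case.

\begin{prop}\label{mtp}
Let $\nu$ be an invariant probability measure on $\Scal$. Then $\nu$ almost every $L$ has no branching conjugate.
\end{prop}

\begin{proof}
For $L\in\Scal$ put
$$
\La(L)=\{g:g^{-1}Lg\in\Bcal\},\qquad \La_\tau(L)=\{g:A_\tau\subset g^{-1}Lg\}.
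$$
By (a) the four sets $\La_\tau(L)$ are disjoint, and by definition
\begin{equation}\label{children}
\La(L)c_i\subset\La(L)\cap\bigl(\La_{(i,0)}(L)\cup\La_{(i,1)}(L)\bigr),\qquad i=1,2.
\end{equation}

The number of points of $\La_\tau(L)$ in a given compact set is bounded independently of $L$. This needs proof only in the Lie case. If $g$ and $gu$ lie in $\La_\tau(L)$, then $g^{-1}Lg$ contains $A_\tau$ and the commutators $a^{-1}uau^{-1}$, $a\in A_\tau$. For $u$ in a fixed neighborhood of $e$ these commutators are trivial by lemma \ref{zass}(3), and then $u=e$ by (b).

By \eqref{children} the same boundedness holds for $\La(L)$. So
$$
\rho(B)=\int\#(\La(L)\cap B)\,d\nu(L)
$$
defines a Radon measure on $G$. It is left invariant, since $\La(gLg^{-1})=g\La(L)$, and therefore also right invariant. The sets $\La(L)c_1$ and $\La(L)c_2$ are disjoint subsets of $\La(L)$, so
$$
\rho(B)\ge\rho(Bc_1^{-1})+\rho(Bc_2^{-1})=2\rho(B).
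$$
Hence $\rho=0$, and $\La(L)$ is a.s.\ empty.
\end{proof}

\begin{cor}\label{nomp}
Let $\mu$ be an ergodic stationary measure on $\Scal$ such that $\mu$ almost every subgroup has a branching conjugate. Then $(\Scal,\mu)$ has no nontrivial measure preserving factor, and it has a prime factor.
\end{cor}

\begin{proof}
The stabilizers of a nontrivial factor are proper and have branching conjugates. If the factor were measure preserving, their law would contradict proposition \ref{mtp}. The proposition, applied to a point mass, also shows that no proper closed normal subgroup is branching. So $(\Scal,\mu)$ is nontrivial and theorem \ref{prime} applies.
\end{proof}

\section{A construction in hyperbolic spaces}\label{sec-con}

Our aim in this section is to produce a compact space to which corollary \ref{nomp} applies.

\begin{thm}\label{compact}
For a suitable alphabet there is a nonempty compact invariant set $\Kcal\subset\Scal$ all of whose members have branching conjugates.
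\end{thm}

We will build a subgroup by adding conjugates of the sets $A_\tau$, one layer at a time. Each step is a combination argument of Klein's type. The point is that the constants do not deteriorate from one layer to the next.

\medskip

{\bf Chains and letters}

Let $Z$ be the symmetric space of $G$, or a Cayley graph of $G$. Fix $o\in Z$, with $o=e$ in the discrete case, and put $|g|=d(o,go)$. We write
$$
(x|y)_w=\tfrac12\bigl(d(w,x)+d(w,y)-d(x,y)\bigr)
$$
and fix $\del>0$ so that, for all points and all geodesics $[x,y]$,
\begin{gather}
(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\del,\label{h1}\\
(x|y)_w\le d(w,[x,y])\le(x|y)_w+\del.\label{h2}
\end{gather}
We mostly use \eqref{h1} in this form: if $(x|z)_w\le C$ and $(x|y)_w>C+\del$, then $(y|z)_w\le C+\del$. The following lemma is standard (see \cite{GH}, \cite{Go}).

\begin{lem}\label{chain}
Let $x_0,\dots,x_n$ be a {\bf $C$-chain}, that is, $(x_{j-1}|x_{j+1})_{x_j}\le C$ for $0<j<n$, and $d(x_j,x_{j+1})>2C+3\del$ for $0<j<n-1$. Then for $0\le j<n$
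\begin{gather*}
(x_0|x_n)_{x_j}\le C+2\del,\\
d(x_0,x_{j+1})\ge d(x_0,x_j)+d(x_j,x_{j+1})-2C-2\del.
\end{gather*}
\end{lem}

\begin{proof}
The second inequality says that $(x_0|x_{j+1})_{x_j}\le C+\del$, which is clear for $j\le1$. If $j\ge2$ and it holds for $j-1$, then $(x_{j-1}|x_0)_{x_j}>C+2\del$, and \eqref{h1} gives it for $j$. By symmetry $(x_{j+1}|x_n)_{x_j}>C+2\del$ for $0<j<n-1$. One more use of \eqref{h1} gives the first inequality.
\end{proof}

The {\bf letters} of an alphabet are $c_1$, $c_2$ and the elements $a^{\pm1}$ with $a\in\bigcup_\tau A_\tau$.

\begin{lem}\label{letters}
There are $\tet>0$ and $b\in G$ such that for every sufficiently large $N$ there is an alphabet with the following properties.
\begin{enumerate}
\item $N-\tet\le|a|\le N+\tet$ for every letter $a$.
\item For each $\tau$ the elements $c_1^{\pm1}$, $c_2^{\pm1}$ and $a^{\pm1}$ $(a\in A_\tau)$ are distinct, and any two of them, $g$ and $g'$, satisfy $(go|g'o)_o\le\tet$.
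\item $(ao|ba'o)_o\le\tet$ for all letters $a,a'$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $s_1,\dots,s_d$ generate a dense subgroup, with $d=\dim G$ in the Lie case. The pairs $(\ga^+,\ga^-)$ of attracting and repelling points of loxodromic elements are dense in $\partial Z\times\partial Z$, and $\partial Z$ has no isolated points. So we can choose, one at a time, loxodromic elements $\ga_1,\ga_2$ and $\ga_{\tau,j}$ $(1\le j\le d)$ such that the sets
$$
\{\ga_i^+,\ga_i^-\},\qquad\{\ga_{\tau,j}^+,\ \ga_{\tau,j}^-,\ s_j^{-1}\ga_{\tau,j}^-\}
$$
are pairwise disjoint and $s_j^{-1}\ga_{\tau,j}^-\ne\ga_{\tau,j}^+$. In the Lie case we take $\ga_{\tau,j}=\exp X_{\tau,j}$, with $X_{\tau,j}$ in the adjoint orbit of a nonzero $\R$-diagonalizable element. This orbit is a connected analytic manifold spanning $\gfr$, so a proper subspace meets it in a nowhere dense set. We can therefore also arrange that $X_{\tau,1},\dots,X_{\tau,d}$ is a basis for each $\tau$.

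Write $\hat\ga$ for the first positive power of $\ga$ with $|\hat\ga|\ge N$, and set
$$
c_i=\hat\ga_i,\qquad A_\tau=\{\hat\ga_{\tau,j}s_j:j\le d\}\cup\{\hat\ga_{\tau',j}:\tau'\ne\tau,\ j\le d\}.
$$
The group generated by $A_\tau\cup A_{\tau'}$ contains every $s_j$, which gives (a). If $X$ is $\R$-diagonalizable, a subspace invariant under $\Ad(\exp X)$ is invariant under $\ad X$, and an element commuting with $\exp X$ fixes $X$. This gives (b). Property (1) is clear. As $N\to\infty$, the points $go$ in (2) converge to distinct points of $\partial Z$, so their Gromov products stay bounded. Finally let $F$ be the finite set of all these limit points, and let $b$ be a high power of a loxodromic element with no fixed point in $F$. Then $bF\cap F=\emptyset$, which gives (3).
\end{proof}

Enlarge $\tet$ so that $|b|\le\tet$ and every point of $Z$ is within $\tet$ of $Go$. Put
$$
q=1+3\del,\qquad C=2\tet+3\del,\qquad D=\tet+C+3\del+1,\qquad R=2C+2D.
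$$
These do not depend on $N$. We now fix a large $N\ge100R$ and the corresponding alphabet. By a chain we will mean a $C$-chain.

\medskip

{\bf Adding a layer}

A {\bf stage} is a pair $(H,W)$, where $H$ is a subgroup such that $d(x,hx)>R$ for all $x\in Z$ and $e\ne h\in H$, and $W$ is a closed $H$-invariant subset of $Z$, containing $o$, such that
\begin{equation}\label{qc}
(y|y')_x\ge d(x,W)-q\qquad(y,y'\in W,\ x\in Z).
\end{equation}
A {\bf site} for this stage is an element $\sig\in G$ such that $|d(\sig o,W)-N|\le D$ and
$$
(y|\sig ao)_{\sig o}\le2\tet+2\del\qquad\text{for all $y\in W$ and all letters $a$}.
$$
Given the first condition, \eqref{qc} and \eqref{h1} show that the second holds as soon as {\it one} point $y\in W$ satisfies $(y|\sig ao)_{\sig o}\le2\tet+\del$ for all letters $a$.

A subset of $G$ is {\bf separated} if $d(\sig o,\sig'o)>R$ for any two of its elements. Every $H$-orbit is separated. Every $H$-invariant separated set of sites is contained in a maximal such set, which we call a {\bf layer}.

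\begin{lem}\label{dense}
Let $\Sig$ be a layer. If $d(x,W)\ge N$, then
$$
d(x,\Sig o)\le d(x,W)-N+R+D.
$$
\end{lem}

\begin{proof}
Moving $x$ towards $W$ we may assume that $d(x,W)=N$. Take $g$ with $d(go,x)\le\tet$, take $y\in W$, and put $z=g^{-1}y$. If $(z|ao)_o\le\tet+\del$ for all letters $a$, then $g$ is a site. Otherwise lemma \ref{letters}(3) and \eqref{h1} give $(z|bao)_o\le\tet+\del$ for all letters $a$. Then $(z|bao)_{bo}\le2\tet+\del$, and $gb$ is a site. In either case there is a site $\sig$ with $d(\sig o,x)\le2\tet\le D$, and by maximality $d(\sig o,\Sig o)\le R$.
\end{proof}

Given a layer $\Sig$ and an $H$-invariant assignment of types $\tau(\sig)$, $\sig\in\Sig$, let $H'$ be the group generated by $H$ and the sets $\sig A_{\tau(\sig)}\sig^{-1}$. Put $T=H'(W\cup\Sig o)$, and let $W'$ be the closure of
\begin{equation}\label{hull}
\{x:(y|y')_x\le1\ \text{for some}\ y,y'\in T\}.
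\end{equation}

\begin{prop}\label{step}
\mbox{}
\begin{enumerate}
\item $(H',W')$ is a stage.
\item $W'$ contains the closed $1$-neighborhood of $W\cup\Sig o$, and lies in the $7N$-neighborhood of $H'W$.
\item The sets $H'\Sig c_1$ and $H'\Sig c_2$ are disjoint, and their union is a separated set of sites for $(H',W')$.
\end{enumerate}
\end{prop}

\begin{proof}
We first check that
\begin{equation}\label{key}
(y|\sig ao)_{\sig o}\le C\qquad(\sig\in\Sig,\ y\in W\cup\Sig o,\ a\text{ a letter}).
\end{equation}
Only the case $y=\sig'o$ with $\sig'\ne\sig$ needs proof. Let $y'$ be a point of $W$ nearest to $y$. Then $(y'|y)_{\sig o}>R/2-D=C$, while $(y'|\sig ao)_{\sig o}\le C-\del$. Now apply \eqref{h1}.

Since $\Sig$ and the types are $H$-invariant, every $h'\in H'$ can be written as
$$
h'=f_1\cdots f_nh,\qquad f_j=\sig_jw_j\sig_j^{-1},
$$
where $h\in H$, $\sig_j\in\Sig$, $\sig_j\ne\sig_{j+1}$, and $w_j$ is a nonempty reduced word in $A_{\tau(\sig_j)}^{\pm1}$. The {\it path} $p(h')$ of such an expression lists, for $j=1,\dots,n$ in turn, the points $f_1\cdots f_{j-1}\sig_jvo$, where $v$ runs over the initial subwords of $w_j$ from the empty word to $w_j$. It is empty if $n=0$. Two consecutive points of the path either have the form $go,gao$ with $a$ a letter, or have the form $g\sig_jo,g\sig_{j+1}o$ with $g=f_1\cdots f_j$. In both cases their distance exceeds $R>2C+3\del$. By lemma \ref{letters}(2) and \eqref{key}, for all $y,y'\in W\cup\Sig o$ the sequence
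\begin{equation}\label{path}
y,\quad p(h'),\quad h'y'
\end{equation}
is a chain.

(1)\ Let $h'\neq e$. We may replace it by a conjugate in $H'$ having an expression with $n$ least possible. If $n=0$, then $h'\in H$ moves every point more than $R$. If $n\ge2$, then $h\sig_1\ne\sig_n$. Otherwise two factors would merge in $f_1^{-1}h'f_1=f_2\cdots f_n(hf_1h^{-1})h$, giving a shorter expression. If $n=1$ and $h\sig_1=\sig_1$, then $h=e$ and we may take $w_1$ cyclically reduced. So for $n\ge1$ the paths $p(h'),h'p(h'),h'^2p(h'),\dots$ join up to a chain, once repeated points are omitted. Each of them contains a step of length at least $N-\tet$. By lemma \ref{chain},
$$
d(\sig_1o,h'^r\sig_1o)\ge r(N-\tet-2C-2\del)\qquad(r\ge1).
$$
Hence $h'$ moves every point by at least $N-\tet-2C-2\del>R$.

To prove \eqref{qc} for $W'$, let $x_1,x_2$ lie in the set \eqref{hull} and let $z\in Z$. By \eqref{h1} there are $y_i\in T$ with $(y_i|z)_{x_i}\le1+\del$, so that $(x_i|y_i)_z\ge d(z,W')-1-\del$. Since $[y_1,y_2]\subset W'$, \eqref{h2} gives $(y_1|y_2)_z\ge d(z,W')-\del$. Two uses of \eqref{h1} yield $(x_1|x_2)_z\ge d(z,W')-q$.

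(2)\ The first assertion follows by taking $y=y'$ in \eqref{hull}. For the second we may assume that $(y|h'y')_x\le1$ with $y,y'\in W\cup\Sig o$. The points $x_j$ of the chain \eqref{path} lie within $C+3\del$ of a geodesic $[y,h'y']$, and $x$ lies within $1+\del$ of it. The projection of $x$ to this geodesic lies between those of some $x_j$ and $x_{j+1}$. Therefore $(x_j|x_{j+1})_x\le2C+7\del+1$. Any two consecutive points of \eqref{path} lie within $2N+D+\tet\le3N$ of a common translate $gW$, $g\in H'$. So \eqref{qc} gives
$$
d(x,gW)\le6N+2C+7\del+1+q<7N.
$$

(3)\ By invariance it is enough to consider $\sig c_i$ with $\sig\in\Sig$. Put $z=\sig c_io$. For $h'\in H'$ and $y'\in W\cup\Sig o$ consider the sequence
\begin{equation}\label{path2}
z,\quad\sig o,\quad p(h'),\quad h'y',
\end{equation}
where $\sig o$ is not repeated if $p(h')$ begins with it. This is again a chain, by lemma \ref{letters}(2) and \eqref{key}. Thus $(z|y)_{\sig o}\le C+2\del$ for every $y\in T$, and so $(y|\sig o)_z\ge N-\tet-C-2\del$. By \eqref{h1}, any $y_1,y_2\in T$ satisfy $(y_1|y_2)_z\ge N-D+1$. It follows that $d(z,W')\ge N-D$. On the other hand $\sig o\in W'$ and $d(z,\sig o)\le N+\tet$. Moreover, for every letter $a$,
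$$
(\sig o|\sig c_iao)_z=(c_i^{-1}o|ao)_o\le\tet.
$$
Hence $\sig c_i$ is a site.

Now let $z'=h'\sig'c_{i'}o$ with $\sig'\in\Sig$. Absorbing $h$ into $\sig'$ we may assume that $h'=f_1\cdots f_n$. Take $y'=\sig'o$ in \eqref{path2}, omit repeated points, and append $z'$. Unless $n=0$, $\sig'=\sig$ and $i'=i$, the result is a chain. Then $(z|z')_{\sig o}\le C+2\del$, so $d(z,z')\ge N-\tet-C-2\del>R$. This proves both separation and disjointness.
\end{proof}

\begin{proof}[Proof of theorem \ref{compact}]
Start with $(H_0,W_0)=(\{e\},\{o\})$ and $\Sig_0=\emptyset$. For $k\ge1$ let $\Sig_k$ be a layer for $(H_{k-1},W_{k-1})$ which contains
$$
H_{k-1}\Sig_{k-1}c_1\cup H_{k-1}\Sig_{k-1}c_2.
$$
It exists by proposition \ref{step}(3). Give $\sig\in\Sig_k$ the type $(i,\ep)$, where $i=2$ on $H_{k-1}\Sig_{k-1}c_2$ and $i=1$ elsewhere, and where $\ep$ is chosen freely on each $H_{k-1}$-orbit. Let $(H_k,W_k)$ be the resulting stage, and put $H=\bigcup_kH_k$. Every nontrivial $h\in H$ has $|h|>R$, so $H$ is a discrete proper subgroup.

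If $\sig\in\Sig_k$ and $w=c_{i_1}\cdots c_{i_n}$, then $\sig w$ lies in $\Sig_{k+n}$ and has a type $(i_n,\ep)$. Hence $\sig^{-1}H\sig$ is branching for every $\sig\in\Sig_\infty=\bigcup_kH\Sig_k$.

Every $x\in Z$ is within $8N$ of $\Sig_\infty o$. Indeed the sets $W_k$ exhaust $Z$, so there is a least $k$ with $d(x,HW_k)<N$. If $k=0$ the claim is clear, as $d(o,\Sig_1o)\le N+D$. If $k>0$, proposition \ref{step}(2) gives $h\in H$ with $N\le d(x,hW_{k-1})\le8N$, and lemma \ref{dense} applies.

Thus $H$ belongs to the set
$$
\Kcal=\{L\in\Scal:\text{ for each $g\in G$ there is $\sig\in\La(L)$ with } d(go,\sig o)\le8N\}.
$$
This set is invariant. It is closed in $\Scal$ because $\Bcal$ is closed and $G$ acts properly on $Z$.
\end{proof}

\begin{rmk}
For free groups, Glasner and Weiss \cite{GW} found minimal sets of subgroups which carry no invariant measure, and \cite{GHL} constructs quasi-invariant measures on maximal subgroups which are singular to all invariant ones. What we need of $\Kcal$ is that invariant measures remain impossible however its members are enlarged within $\Scal$.
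\end{rmk}

\section{Prime systems for groups of rank one}

\begin{thm}\label{lie}
Let $G$ be a connected simple Lie group of real rank one with finite center, and let $m$ be admissible. There is a continuum of pairwise non-isomorphic prime ergodic $m$-systems which are neither proximal nor measure preserving.
\end{thm}

\begin{proof}
We may assume that the center is trivial. The compact space $\Kcal$ carries an ergodic stationary measure. By corollary \ref{nomp} the resulting system has a prime factor $\Ycal$, which is not measure preserving. Almost every stabilizer of $\Ycal$ contains a conjugate of $A_{(2,0)}$ or of $A_{(2,1)}$, so it is discrete by lemma \ref{zass}(1). By theorem \ref{furst}, $\Ycal$ is not proximal.

For $t\in[1,2]$ repeat the construction with the element $\ga_{(1,0),1}=\exp X$ of lemma \ref{letters} replaced by $\exp tX$. We obtain a system $\Ycal_t$ in which almost every stabilizer contains a conjugate of $\exp n_ttX$, for some integer $n_t\ge1$. In a system with discrete stabilizers, the elements of $G_x$ can be enumerated by a sequence of Borel functions of $x$. So only countably many numbers occur with positive probability as translation lengths in $G_x$. Each isomorphism class therefore contains $\Ycal_t$ for only countably many $t$.
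\end{proof}

\begin{thm}\label{char}
Let $G$ be a connected semisimple Lie group with finite center, and let $m$ be admissible. The following are equivalent.
\begin{enumerate}
\item Every nontrivial ergodic $m$-system has a nontrivial factor which is proximal or measure preserving.
\item Every prime ergodic $m$-system is proximal or measure preserving.
\item $G$ has no simple factor of real rank one.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (1) implies (2). That (2) implies (3) is theorem \ref{lie}, applied to a quotient of $G$. That (3) implies (1) is the theorem of Nevo and Zimmer \cite[Theorem 1]{NZ3}: if every noncompact simple factor has real rank at least two, then an ergodic system which is not measure preserving has a factor $G/Q$ with $Q$ a proper parabolic subgroup.
\end{proof}

\section{Towers do not suffice in any rank}

{\bf Definition:} An $m$-system $\Xcal$ is a {\bf tower} if it has an increasing family of factors $\Xcal_\al$, indexed by the ordinals $\al\le\al_0$, with the following properties. The system $\Xcal_0$ is trivial and $\Xcal_{\al_0}=\Xcal$. Each extension $\Xcal_{\al+1}\to\Xcal_\al$ is proximal or measure preserving. At a limit ordinal, $\Xcal_\al$ is generated by the preceding factors.

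Towers for $SL(n,\R)$ are considered in \cite[section 4]{FG}, and in higher rank the theorem of Nevo and Zimmer always provides a first step. To show that the process can stop short we induce from a parabolic subgroup, a device used for the study of entropy in \cite{NZ2} and \cite{BZ}.

\begin{thm}\label{tower}
For every connected noncompact semisimple Lie group with finite center and every admissible $m$ there is an ergodic $m$-system which is not a tower.
\end{thm}

\begin{proof}
Passing to a quotient we assume that $G$ is a simple group. Let $Q\supset P$ be the parabolic subgroup whose Levi part corresponds to a single simple root; in rank one $Q=G$. Its Lie algebra, modulo the radical and the compact factors, is a simple algebra $\mathfrak s$ of real rank one. The homomorphism $\rho:Q\to\Aut(\mathfrak s)$ maps the identity component $Q^0$ onto the simple group $S=\Aut(\mathfrak s)^0$, and it maps $P^0$ onto a nontrivial connected subgroup. Let $\Kcal\subset\Scal(S)$ be given by theorem \ref{compact}, and let $Q^0$ act on it through $\rho$. As $Q/Q^0$ is finite, the induced space $X=G\times_{Q^0}\Kcal$ is compact. Let $\mu$ be an ergodic stationary measure on it.

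Let $\la$ be the $P$-invariant measure of theorem \ref{furst}. An invariant $\mu$-conull set is $\la$-conull. So for every factor $\Ycal$ the image $\la_Y$ of $\la$ is defined, and by uniqueness it is the $P$-invariant measure of $\Ycal$. For the factor $G/Q$ it is the point mass at $eQ$. Thus $\la$ is carried by the points $[g,H]$, where $H\in\Kcal$ and $g$ lies in a finite set $F$ of representatives for $Q/Q^0$. The stabilizer of such a point is the preimage in $Q^0$ of the normalizer in $S$ of $\rho(g)H\rho(g)^{-1}$. It follows that for $\la_Y$ almost every $y$ the group $G_y$ contains $Q^0\cap\ker\rho$, and that $S_y=\rho(G_y\cap Q^0)$ is a closed subgroup of $S$ with
\begin{equation}\label{big}
S_y\supset\rho(g)H\rho(g)^{-1}\qquad\text{for some } g\in F,\ H\in\Kcal.
\end{equation}

Call the factor $\Ycal$ {\it small} if $S_y=S$ for $\la_Y$ almost every $y$, that is, if $Q^0$ fixes $\la_Y$ almost every point. The trivial factor is small, and a factor generated by small factors is small. The system $(X,\mu)$ itself is not small, since no member of $\Kcal$ is normal. So it suffices to show that if $\pi:(Y',\nu')\to(Y,\nu)$ is a measure preserving or a proximal extension of factors, and $\Ycal$ is small, then so is $\Ycal'$.

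Suppose that $\pi$ is measure preserving. The uniqueness in theorem \ref{furst} gives $\la_{Y'}=\int\nu'_y\,d\la_Y(y)$. Since $Q^0$ fixes $\la_Y$ almost every $y$, the measure $\la_{Y'}$ is $Q^0$-invariant. Hence the law of $S_{y'}$ is invariant under conjugation by $S$, and so is its image under each automorphism $\rho(g)^{-1}$, $g\in F$. By \eqref{big} and proposition \ref{mtp}, this law gives no mass to proper subgroups.

Suppose that $\pi$ is proximal. By theorem \ref{furst} it is one-to-one on a set of full $\la_{Y'}$ measure. Each $p\in P^0$ preserves $\la_{Y'}$ and satisfies $\pi(py')=\pi(y')$ a.e., so it fixes almost every $y'$. Using a countable dense set of such $p$ we get $S_{y'}\supset\rho(P^0)$ a.e. Thus $S_{y'}$ is not discrete. By \eqref{big} it contains an irreducible set, and lemma \ref{zass}(1) gives $S_{y'}=S$.
\end{proof}

\section{Prime systems for hyperbolic groups}

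\begin{thm}\label{hyp}
Let $G$ be a non-elementary hyperbolic group and let $m$ be admissible, with $\sum_g m(g)|g|<\infty$. There is a prime ergodic $m$-system which is neither proximal nor measure preserving.
\end{thm}

There is now no list of the proximal systems, and we must choose the stationary measure on $\Kcal$ with care. We do this by making the construction of section \ref{sec-con} random. Complete each layer $\Sig_k$ by going through a fixed enumeration of $G$ and adding an $H_{k-1}$-orbit of sites whenever possible. Then choose $\ep$ on each $H_{k-1}$-orbit in $\Sig_k$ by tossing an independent fair coin. Let $\Fcal_k$ be the $\sig$-algebra generated by the coins of the first $k$ layers, so that $\Sig_k$ is $\Fcal_{k-1}$-measurable. We obtain a random subgroup $H\in\Kcal$.

With $\xi_1,\xi_2,\dots$ independent of the coins, put
$$
u_t=(\xi_t\cdots\xi_1)^{-1},\qquad x_t=u_t^{-1}Hu_t.
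$$
Then $d(u_{t-1},u_t)=|\xi_t|$, and $x_t=\xi_t\cdot x_{t-1}$ is a Markov chain on $\Kcal$. For $\ep=0,1$ let $E_\ep$ be the clopen set of the $L\in\Kcal$ which contain $A_{(1,\ep)}$ or $A_{(2,\ep)}$. If $u_t$ lies in $\Sig_k$ and its coin shows $\ep$, then $x_t\in E_\ep$. Let $V_n$ be the number of $k$ for which $\Sig_k$ meets $\{u_1,\dots,u_n\}$. The layers are disjoint, since $\Sig_k\subset W_k\setminus W_{k-1}$, and so $V_n\le n$.

\begin{lem}\label{visits}
There is $\ka>0$ such that $\PP(V_n\ge\ka n)\ge\ka$ for all large $n$.
\end{lem}

\begin{proof}
Let $U$ be the representation of $G$ on $\bigoplus_{L\in\Kcal}\ell^2(G/L)$. We claim that $U(m)=\sum m(g)U(g)$ has spectral radius less than $1$. Otherwise it has an approximate eigenvalue $z$ with $|z|=1$, and there are unit vectors $v_j$ with
$$
\sum_gm(g)\|U(g)v_j-zv_j\|^2=2-2\,\mathrm{Re}\,\langle U(m)v_j,zv_j\rangle\to0.
$$
The probability vectors $|v_j|^2$ are then asymptotically invariant. Their images under the maps $gL\mapsto gLg^{-1}$ accumulate at an invariant measure on $\Kcal$, contrary to proposition \ref{mtp}. So there is $\chi>0$ such that, for large $n$, $m^{*n}(gL)\le e^{-2\chi n}$ for all $g\in G$ and $L\in\Kcal$.

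By proposition \ref{step}(2), if $d(u_n,W_k)<N$ then $u_n\in Hg$ for some $g$ with $|g|\le(7k+1)N$. Choose $\beta>0$ so that, for large $n$, the ball of radius $(7\beta n+1)N$ has at most $e^{\chi n}$ elements. Define
$$
t_k=\min\{t:d(u_t,W_{k-1})\ge N\}.
$$
Then with probability tending to $1$ we have $t_k\le n$ for all $k\le\beta n$.

If $t_k=t_{k'}=t$ with $k<k'$, then $d(u_t,W_{k-1})\ge N+k'-k$ by proposition \ref{step}(2), while $d(u_{t-1},W_{k-1})<N$. So $t$ equals $t_k$ for at most $|\xi_t|$ values of $k$. Choose $r$ with $\sum_{|g|>r}m(g)|g|<\beta/4$. By the law of large numbers, with probability tending to $1$ there are at least $\beta n/2$ values of $k$ with $t_k\le n$ and $|\xi_{t_k}|\le r$. For each of them lemma \ref{dense} gives $d(u_{t_k},\Sig_k)\le r+R+D$.

There are $r'$ and $p>0$ such that the walk visits any prescribed element at distance at most $r+R+D$ within $r'$ steps with probability at least $p$. Given the coins, $t_k$ is a stopping time. Therefore $\EE V_{n+r'}\ge p\beta n/3$ for large $n$. As $V_n\le n$, the lemma holds with $\ka=p\beta/8$.
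\end{proof}

\begin{lem}\label{both}
There is an ergodic stationary measure $\mu$ on $\Kcal$ such that, with positive probability, both $\mu_\om(E_0)>0$ and $\mu_\om(E_1)>0$.
\end{lem}

\begin{proof}
Suppose not. We will show that the coins met by the walk can then be guessed from its increments, and reach a contradiction by counting the guesses.

Let $\bar\mu$ be the limit of the averages of the laws of $x_0,\dots,x_{n-1}$, as $n\to\infty$ along some infinite set $I$. It is stationary. Write $\bar\mu=\int\mu\,d\zeta(\mu)$ for its ergodic decomposition. By our assumption, for each ergodic $\mu$,
$$
\lim_{r\to\infty}\sum_gm^{*r}(g)\min_\ep g\mu(E_\ep)=\EE\min_\ep\mu_\om(E_\ep)=0.
$$
Put $\al=\ka^2/32$. Fix $r$ for which the $\zeta$-integral of this sum is less than $\al$, and fix a finite set $F\subset G$ with $m^{*r}(F)>1-\al$. Let $\Phi$ be the finite set of functions $\phi:G\to\{0,1\}$ which vanish off $F$. Then
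\begin{equation}\label{guess}
\int\min_{\phi\in\Phi}\sum_gm^{*r}(g)\,g\mu(E_{\phi(g)})\,d\zeta(\mu)<2\al.
\end{equation}

Choose an integer $M$ with $|\Phi|\le e^{\ka M/16}$, and for $s\ge0$ let
$$
B_s=\min_{\phi\in\Phi}\#\{t\in(s+r,s+r+M]:x_t\in E_{\phi(\xi_t\cdots\xi_{t-r+1})}\}.
$$
This is a function of $x_s$ and the next $r+M$ increments. Averaging over these increments gives $f(x_s)$, where $f$ does not depend on $s$ and is continuous because the sets $E_\ep$ are clopen. If $x_s$ has a stationary law $\mu$, then $x_{t-r}$ has the same law and is independent of $\xi_{t-r+1},\dots,\xi_t$. So \eqref{guess} gives $\int f\,d\bar\mu<2\al M$. Hence $\sum_{s<n}\EE B_s<2\al Mn$ for large $n\in I$, and some residue class $J\subset[0,n)$ modulo $M$ satisfies $\sum_{s\in J}\EE B_s<2\al n$. By Markov's inequality and lemma \ref{visits},
\begin{equation}\label{lower}
\PP\Bigl(V_n\ge\ka n\ \text{ and }\ \sum_{s\in J}B_s\le\ka n/8\Bigr)\ge\ka/2.
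\end{equation}

The disjoint intervals $(s+r,s+r+M]$, $s\in J$, cover all but at most $r+M$ points of $[1,n]$. A choice of $\phi_s\in\Phi$ for each $s\in J$ determines a sequence $e_1,\dots,e_n$, namely $e_t=\phi_s(\xi_t\cdots\xi_{t-r+1})$ on the interval of $s$, and $e_t=0$ at the uncovered points. This gives at most $|\Phi|^{n/M+1}$ sequences, which depend on the increments but not on the coins. For large $n$, on the event in \eqref{lower}, one of them satisfies
\begin{equation}\label{few}
V_n\ge\ka n\quad\text{and}\quad\#\{t\le n:x_t\in E_{e_t}\}\le\ka n/4.
\end{equation}

Now fix the increments and one sequence $(e_t)$. For each $k$ consider the first $t\in[1,n]$ with $u_t\in\Sig_k$, if there is one. Its existence and its value are $\Fcal_{k-1}$-measurable. So, given $\Fcal_{k-1}$, the coin of $u_t$ shows $e_t$ with probability $\frac12$, and in that case $x_t\in E_{e_t}$. Taken in order of increasing $k$, these $V_n$ trials form an initial segment of a sequence of independent fair trials, and they concern distinct times $t$. By Hoeffding's inequality, applied to the first $\lceil\ka n\rceil$ trials, \eqref{few} has probability at most $e^{-\ka n/8}$. The probability in \eqref{lower} is therefore at most
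$$
|\Phi|^{n/M+1}e^{-\ka n/8}\le|\Phi|\,e^{-\ka n/16}.
$$
For large $n$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of theorem \ref{hyp}]
Let $\mu$ be as in lemma \ref{both}, and let $\pi:(\Kcal,\mu)\to(Y,\nu)$ be a proximal factor. Then a.s.\ $\pi_*\mu_\om=\del_{y(\om)}$, and the stabilizer of $y(\om)$ contains $\mu_\om$ almost every $L$. With positive probability it thus contains some $A_{(i,0)}$ and some $A_{(i',1)}$, and so equals $G$. Since $y(\om)$ has law $\nu$, the factor is trivial. The prime factor provided by corollary \ref{nomp} is therefore neither proximal nor measure preserving.
\end{proof}

\begin{rmk}
The theorem passes to every finitely generated group which has a non-elementary hyperbolic quotient. The moment condition was used only in lemma \ref{visits}. Without it, corollary \ref{nomp} still gives a prime system which is not measure preserving.
\end{rmk}

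All the systems constructed here have nontrivial stabilizers, and the proofs depend on this.

\begin{prob}
Is there an essentially free prime ergodic system of a simple group of real rank one which is neither proximal nor measure preserving? Does theorem \ref{hyp} hold without a moment condition?
\end{prob}

\end{document}
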